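\documentclass{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\title[Cubic wave equation in two dimensions]
{Unbounded orbits on $\T^2$ and global existence on closed surfaces for the defocusing cubic wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study real solutions with infinite energy of
\[
\partial_{tt}u-\Delta u=-u^3
\]
in two space dimensions. On $\T^2$ we prove that for every $\frac14<s<\frac12$ the generic solution in $H^s\times H^{s-1}$ is unbounded in time. On an arbitrary closed Riemannian surface we prove global well-posedness for every $s>\frac14$, and we deduce symplectic nonsqueezing in $H^{1/2}\times H^{-1/2}$. This answers, for surfaces, a question of Roy. The proofs rest on the flux of energy through null surfaces. For the growth, the flux shows that a thin self-similar pulse evolves almost independently of any smooth solution to which it is added. For global existence, the flux controls the action of the low frequencies on the high frequencies, through a weighted $L^2$ estimate.
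\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a smooth compact Riemannian surface without boundary, for instance $\T^2:=\R^2/\mathbb Z^2$. Our subject is the equation
\begin{equation}\label{eq:NLW}
\partial_{tt}u-\Delta u=-u^3
\end{equation}
on $M$, with real data in $\HH^s:=H^s(M)\times H^{s-1}(M)$. The Sobolev norms are $\|f\|_{H^s}:=\|(1-\Delta)^{s/2}f\|_{L^2}$, and we write $u[t]:=(u(t),\partial_tu(t))$.

The Strichartz estimates give local well-posedness for $s>\frac14$ (see \cite{Kap,LS} and Section \ref{sec:local}). The number $\frac14$ is the exponent attached to the Lorentz symmetry. For $s\ge1$ the solutions are global, because
\[
E(u):=\int_M\Big(\frac12(\partial_tu)^2+\frac12|\nabla u|^2+\frac14u^4\Big)\,dx
\]
is conserved. For $s<1$ the energy may be infinite, and two questions arise: do the solutions exist for all time, and do they stay bounded?

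On $\T^2$, global existence was obtained by Bourgain \cite{Bbook} for $s\ge\frac12$ and by Roy \cite{Roy} for $s>\frac25$. The bounds given by their methods deteriorate with time. Bourgain also derived a weak turbulence property from nonsqueezing in the symplectic space $\HH^{1/2}$. His argument uses the Fourier analysis of the torus, and Roy \cite[Remark 1.4]{Roy} asked for global existence in $\HH^{1/2}$, with the same consequence, on general compact manifolds.

Our first theorem answers the second question negatively on the torus, at every regularity between the local threshold and the symplectic one.

\begin{thm}\label{thm:growth}
Let $M=\T^2$ and $\frac14<s<\frac12$, and set $\beta_s:=\frac{(1-2s)^2}{6(1+4s)}$. There is a dense $G_\delta$ subset of $\HH^s$ such that, for data in this set, the solution of \eqref{eq:NLW} is global and
\[
\limsup_{t\to\pm\infty}\frac{\|u(t)\|_{H^s}}{(\log|t|)^{\beta}}=\infty
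\qquad\text{for all }\beta<\beta_s .
\]
\end{thm}

The next two theorems answer the first question, and Roy's question, on all closed surfaces.

\begin{thm}\label{thm:gwp}
Let $M$ be any closed Riemannian surface and let $s>\frac14$. Every solution of \eqref{eq:NLW} with data in $\HH^s$ is global. The map $u[0]\mapsto u[t]$ is Lipschitz on bounded subsets of $\HH^s$, uniformly for $t$ in bounded intervals.
\end{thm}

Let $(e_j)$ be a real orthonormal basis of $L^2(M)$ with $(1-\Delta)e_j=\omega_j^2e_j$, $\omega_j>0$. The functions $z_j(f_0,f_1):=\omega_j^{1/2}\langle f_0,e_j\rangle+i\omega_j^{-1/2}\langle f_1,e_j\rangle$ are Darboux coordinates on $\HH^{1/2}$, and $\sum_j|z_j(f)|^2=\|f\|_{\HH^{1/2}}^2$.

\begin{thm}\label{thm:ns}
Let $M$ be any closed Riemannian surface. Given $f\in\HH^{1/2}$, $R>r>0$, an index $j$, $\zeta\in\mathbb C$ and $t\in\R$, there is a solution of \eqref{eq:NLW} such that
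\[
\|u[0]-f\|_{\HH^{1/2}}\le R\qquad\text{and}\qquad|z_j(u[t])-\zeta|>r .
\]
\end{thm}

\begin{rem}
We make no claim about growth for $s\ge\frac12$, about the optimality of the logarithmic rate, or about the endpoint $s=\frac14$.
\end{rem}

We turn to the ideas and the plan. In Section \ref{sec:strategy} we reduce Theorems \ref{thm:growth} and \ref{thm:gwp} to two statements about smooth solutions. Sections \ref{sec:bounds} and \ref{sec:local} contain the tools.

In Section \ref{sec:growth} we perturb an arbitrary smooth solution on $\T^2$ by a planar pulse of width $h$ and height $b\sim h^{s-1/2}$, moving at the speed of light. The pulse needs a time of order $h^{-2s}$ to evolve, and we know nothing of the underlying solution over such times except its conservation laws. These turn out to be enough. For $s>\frac14$ the difference between energy and momentum is bounded uniformly in $h$, and it limits the energy that can enter the pulse through its front. Nothing can enter from behind. For $s<\frac12$ we have $b\gg1$, so what does enter is negligible. The pulse then follows a self-similar solution of a one-dimensional equation, whose $H^s$ norm grows.

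In Section \ref{sec:gwp} we cut the solution at a frequency $N$, as in \cite{Bbook,CKSTT1,Roy}. We estimate the flux of the low frequency part $v$ through all achronal surfaces, rather than its energy alone, and we do not subdivide the time interval. If the flux is at most $E$, then $v^2$ acts on high frequency waves like a potential of size $E^{2/3}$. Such a potential is a perturbation at frequency $N$ when $E^{2/3}\ll N$. For $E\sim N^{2(1-s)}$ this is exactly the condition $s>\frac14$. Theorem \ref{thm:ns} is proved in Section \ref{sec:ns}.

\begin{rem}
Bourgain \cite{B96} constructed unbounded orbits for a cubic wave equation with a modified Laplacian. Large finite growth for the cubic Schr\"odinger equation on $\T^2$ is due to \cite{CKSTT2}. Unbounded orbits are known for the Szeg\H o equation \cite{GG} and on product spaces \cite{HPTV}. Recently Chen obtained them for the half-wave equation on the circle \cite{Ch1} and for the cubic Schr\"odinger equation on $\T^2$ \cite{Ch2}. These results concern norms above the energy. The passage from a dense set of strongly unstable data to unbounded orbits follows Hani \cite{Hani}. Nonsqueezing for wave equations goes back to Kuksin \cite{Kuk}; see \cite{Men} for $\T^3$.
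\end{rem}

\begin{rem}
Several ingredients have precedents. A plane wave parametrix is paired with the flux through null hypersurfaces in \cite{KRS}. The flux is used for random data in \cite{Bri}, and for decay in one dimension in \cite{LT}. Proposition \ref{prop:weighted} is an inequality of Mizohata--Takeuchi type (see e.g.\ \cite{CIW}), with a derivative on the weight. The frequency envelope of Subsection \ref{ss:high} is a form of the induction on frequency used by Dodson \cite{Dod} for radial waves on $\R^3$. The closest work in spirit to Section \ref{sec:gwp} is that of Su and Zhao \cite{SZ}. They combine such an induction with an interaction identity between high frequency mass and low frequency energy, and reach $s>\frac12$ for the cubic Schr\"odinger equation on $\R^3$.
\end{rem}

\section{Notation}

Let $D:=\sqrt{-\Delta}$ and $\Box:=\partial_{tt}-\Delta$, and let $d$ be the distance on $M$. Fix an even smooth function $\eta$ with $0\le\eta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letters $H,K,L,N$ denote dyadic numbers $\ge1$. We set
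\[
S_K:=\eta(D/K),\qquad P_1:=S_1,\qquad P_K:=S_K-S_{K/2}\ \ (K\ge2),\qquad u_K:=P_Ku .
\]

We use the semiclassical functional calculus \cite[Chapter 14]{Zw} in the following form. Let $S$ be $S_K$ or $e^{\Delta/K^2}$, and let $X,X'$ be smooth vector fields. If $Q$ is one of $S$, $K^{-1}XS$, $K^{-1}SX$, then $Q$ and $[X',Q]$ have kernels bounded by
\begin{equation}\label{eq:kernel}
C_nK^2(1+Kd(x,y))^{-n}\qquad\text{for every }n,
\end{equation}
uniformly for $X,X'$ in bounded subsets of $C^\infty$. The kernel of $e^{\Delta/K^2}$ is nonnegative, and it is $\gtrsim K^2$ when $d(x,y)\le K^{-1}$.

If $F=f_1f_2f_3$, where each $f_i$ has $D$-spectrum in $[0,2H]$, then Bernstein's inequality gives $\|\Delta^nF\|_{L^\infty}\lesssim_nH^{2n+3}\prod\|f_i\|_{L^2}$. Hence, for $K\ge H$,
\begin{equation}\label{eq:sep}
\|P_KF\|_{L^\infty}+\|(1-S_K)F\|_{L^\infty}\lesssim_n(H/K)^nH^3\prod\|f_i\|_{L^2}.
\end{equation}

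Space-time norms are taken on $J\times M$, where $J=[0,T]$. Except in Section \ref{sec:growth}, $T\le T_0$ for a small $T_0=T_0(M)$. The frequency localized Strichartz estimate (see \cite{Kap,LS}) reads
\begin{equation}\label{eq:str}
\|e^{\pm itD}P_Kf\|_{L^4_tL^\infty_x}\lesssim K^{3/4}\|f\|_{L^2}.
\end{equation}
Define
\[
Z_K(u):=\|u_K\|_{L^\infty_tL^2_x}+K^{-1}\|\partial_tu_K\|_{L^\infty_tL^2_x}+K^{-3/4}\|u_K\|_{L^4_tL^\infty_x}.
\]
If $\Box u=F_1+F_2$, then \eqref{eq:str}, its dual and the Christ--Kiselev lemma \cite{CK} give
\begin{equation}\label{eq:lin}
Z_K(u)\lesssim\|u_K[0]\|_{\HH^0}+K^{-1}\|P_KF_1\|_{L^1_tL^2_x}+K^{-1/4}\|F_2\|_{L^{4/3}_tL^1_x}.
\end{equation}
Finally, $\Box^{-1}F$ is the solution of $\Box u=F$ with $u[0]=0$.

\section{General strategy}\label{sec:strategy}

The first two theorems follow from the next two propositions.

\begin{prop}\label{prop:inst}
Let $M=\T^2$, $\frac14<s<\frac12$ and $0<\vartheta\le1$, and let $f$ be smooth data. There are smooth solutions $u^{(n)}$ of \eqref{eq:NLW} and times $T_n\to\infty$ such that
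\[
\|u^{(n)}[0]-f\|_{\HH^s}\lesssim_s\vartheta,\qquad\|u^{(n)}(T_n)\|_{H^s}\gtrsim_s\vartheta(\log T_n)^{\beta_s}.
\]
\end{prop}

\begin{prop}\label{prop:apriori}
Let $\frac14<\sigma'<\sigma\le\frac14+\frac1{100}$. If $u$ is a smooth solution of \eqref{eq:NLW} on $[0,T]\times M$, with $T\le T_0(M)$ and $\|u[0]\|_{\HH^\sigma}\le R$, then
\[
\sup_{0\le t\le T}\|u[t]\|_{\HH^{\sigma'}}\le C(M,R,\sigma,\sigma').
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:gwp}]
Choose $\sigma'<\sigma\le s$ as in Proposition \ref{prop:apriori}. By Section \ref{sec:local}, the time step of the local theory at any given regularity above $\sigma'$ depends only on the $\HH^{\sigma'}$ norm. Hence smooth data in a ball of $\HH^s$ reach the time $T_0$ in a bounded number of steps, with bounded $\HH^s$ norms and Lipschitz dependence. By density the same holds for all data in the ball. Since $T_0$ does not depend on the data, we may iterate. Negative times follow by time reversal.
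\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
For an integer $n\ge2$ and a rational $\beta<\beta_s$, consider the data for which $\|u(t)\|_{H^s}>n(\log t)^\beta$ at some time $t>n$. This set is open by Theorem \ref{thm:gwp}, and dense by Proposition \ref{prop:inst}. The same is true of its image under time reversal. Baire's theorem applies to the intersection of all these sets.
\end{proof}

In the proof of Proposition \ref{prop:apriori} we may lift $u$ to the orientation cover. We therefore assume in Sections \ref{sec:bounds} and \ref{sec:gwp} that $M$ is oriented.

\section{The flux bounds and the weighted bound}\label{sec:bounds}

\subsection{The flux bounds}
Let $v$ be smooth on $J\times M$, and let $\psi:M\to J$ be $1$-Lipschitz. The flux of $v$ through the graph $t=\psi(x)$ is
\[
\mathrm{Fl}(v,\psi):=\int_M\Big(\frac12|\nabla v+v_t\nabla\psi|^2+\frac12(1-|\nabla\psi|^2)v_t^2+\frac14v^4\Big)(\psi(x),x)\,dx .
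\]
The integrand equals $e+v_t\nabla\psi\cdot\nabla v$, where $e$ is the energy density. Integrating $\partial_te-\operatorname{div}(v_t\nabla v)=v_t(\Box v+v^3)$ below the graph gives
\begin{equation}\label{eq:fluxid}
\mathrm{Fl}(v,\psi)=E(v(0))+\iint_{0<t<\psi(x)}v_t\,(\Box v+v^3)\,dx\,dt .
\end{equation}
Let $\mathrm{Fl}(v,J)$ be the supremum of $\mathrm{Fl}(v,\psi)$ over all such $\psi$. It dominates $\sup_JE(v(t))$.

Now let $\psi:M\to\R$ be any $1$-Lipschitz function. Let $X_\psi$ be the vector field obtained by rotating $\nabla\psi$ by a right angle. When we integrate over a graph, the integrand is understood to vanish where $t\notin J$. We have
\begin{align*}
X_\psi v&=X_\psi\cdot(\nabla v+v_t\nabla\psi),\\
v_t+\nabla\psi\cdot\nabla v&=\nabla\psi\cdot(\nabla v+v_t\nabla\psi)+(1-|\nabla\psi|^2)v_t .
\end{align*}
Truncating $\psi+c$ so that it takes values in $J$, we get for all $c\in\R$
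\begin{equation}\label{eq:fluxbd}
\int_M\big(|X_\psi v|^2+|v_t+\nabla\psi\cdot\nabla v|^2+v^4\big)(\psi(x)+c,x)\,dx\lesssim\mathrm{Fl}(v,J).
\end{equation}

\subsection{The weighted bound}
Fix a small $r_0>0$ and large constants $C_j$, depending only on $M$. A pair $(\psi,B)$ is \emph{admissible} if $B$ is a ball of radius $r_0$ and $\psi\in C^\infty(M)$ satisfies
\[
|\nabla\psi|\le1\text{ on }M,\qquad|\nabla\psi|=1\text{ on }2B,\qquad\|\nabla\psi\|_{C^j}\le C_j\text{ for all }j.
\]
For a smooth $V\ge0$ on $J\times M$ let
\[
[V]:=\sup_{(\psi,B)\text{ admissible}}\int_B\big(V+|X_\psi V|\big)(\psi(x),x)\,dx .
\]

Small pieces of null surfaces are admissible. Indeed, let $|\nabla\psi_0|=1$ on $20B$, with uniform bounds on the derivatives, and let $t_0$ be the value of $\psi_0$ at the center. Take a smooth $\zeta$ with $0\le\zeta'\le1$, $|\zeta|\le3r_0$, and $\zeta(\tau)=\tau$ for $|\tau|\le2r_0$. Take a smooth $\psi_1$ with $|\nabla\psi_1|\le1$, equal to $-4r_0$ on $2B$ and to $4r_0$ outside $19B$. Let $\widetilde{\max}$ be a mollification of the maximum that agrees with it when the arguments differ by at least $r_0$. Its two partial derivatives are nonnegative with sum $1$. Hence
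\[
\psi:=t_0+\widetilde{\max}\big(\zeta(\psi_0-t_0),\psi_1\big),
\]
extended by a constant, is admissible, and it equals $\psi_0$ on $2B$. In particular, covering $M$ by such balls and translating in time, we get $\iint V\lesssim[V]$.

\begin{prop}\label{prop:weighted}
For all $K$ and all smooth $V\ge0$,
\[
\iint_{J\times M}V\,|e^{\pm itD}P_Kf|^2\,dx\,dt\lesssim\log(2K)\,[V]\,\|f\|_{L^2}^2 .
\]
\end{prop}

\begin{proof}
By conjugation it suffices to treat the sign $+$. We use the Lax parametrix (see e.g.\ \cite[Section 10.2]{Zw}). Up to a remainder that is $O(\|f\|_{L^2})$ in $L^\infty_{t,x}$, the function $e^{itD}P_Kf$ is a sum of boundedly many terms, each given in a chart by
\[
\int_{\R^2}e^{i\Phi(t,x,\xi)}a(t,x,\xi/K)g(\xi)\,d\xi,\qquad\|g\|_{L^2}\lesssim\|f\|_{L^2}.
\]
The phase is homogeneous of degree one in $\xi$, with $\partial_t\Phi=|\nabla\Phi|$ and $\Phi(0,x,\xi)=x\cdot\xi$. The amplitude is bounded in $C^\infty$ uniformly in $K$. It is supported where $x$ lies in a fixed compact subset of the chart, $\frac14\le|\xi|/K\le4$, and $\theta:=\xi/|\xi|$ lies in a short arc $\Gamma$. The remainder is harmless, because $\iint V\lesssim[V]$.

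Expand $a$ in a Fourier series in $|\xi|/K$. The coefficients decay rapidly in $C^1$. In polar coordinates we are therefore reduced to a function
\[
\int_\Gamma a_\theta(t,x)\,g_\theta(\Phi_\theta(t,x))\,d\theta,\qquad\int_\Gamma\|g_\theta\|_{L^2(\R)}^2\,d\theta\lesssim K\|f\|_{L^2}^2,
\]
where $\Phi_\theta:=\Phi(\cdot,\cdot,\theta)$ and $g_\theta$ has frequencies in $[K/4,4K]$. We claim that
\begin{equation}\label{eq:pair}
\Big|\iint Va_\theta\overline{a_{\theta'}}\,g_\theta(\Phi_\theta)\overline{g_{\theta'}(\Phi_{\theta'})}\,dx\,dt\Big|
\lesssim\frac{[V]}{1+K|\theta-\theta'|}\|g_\theta\|_{L^2}\|g_{\theta'}\|_{L^2}.
\end{equation}
The proposition follows by integration in $\theta$ and $\theta'$, since $\int_\Gamma(1+K|\theta-\theta'|)^{-1}d\theta'\lesssim K^{-1}\log(2K)$.

Choose a real Schwartz function $k$ such that $h:=k'$ has Fourier transform $1$ on $[\frac14,4]$. Put $h_K:=Kh(K\cdot)$ and $k_K:=Kk(K\cdot)$. Since $g_\theta=h_K*g_\theta$, the integral in \eqref{eq:pair} equals $\iint\mathcal K(z,z')g_\theta(z)\overline{g_{\theta'}(z')}\,dz\,dz'$, where
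\[
\mathcal K(z,z'):=\iint Va_\theta\overline{a_{\theta'}}\,h_K(\Phi_\theta-z)\,h_K(\Phi_{\theta'}-z')\,dx\,dt .
\]
We have $\partial_t\Phi_\theta\sim1$, and each level set of $\Phi_\theta$ is a graph $t=\psi_0(x)$ with $|\nabla\psi_0|=1$. Its part in the support of $a_\theta$ is covered by boundedly many admissible pieces. Let $X$ be the rotation of $\nabla\Phi_\theta$ by a right angle. On the level set, $X=-\partial_t\Phi_\theta\,X_{\psi_0}$. Using $\Phi_\theta$ as a variable in place of $t$, we obtain
\begin{equation}\label{eq:level}
\sup_z\iint_{\operatorname{supp}a_\theta}(V+|XV|)\,|h_K(\Phi_\theta-z)|\,dx\,dt\lesssim[V].
\end{equation}
In particular $\int|\mathcal K|\,dz'\lesssim[V]$.

Next, $X\Phi_\theta=0$, while the derivative of $X\Phi_{\theta'}$ in $\theta'$ is nonzero at $t=0$, $\theta'=\theta$. As $T_0$ and $\Gamma$ are small, $X\Phi_{\theta'}=|\theta-\theta'|\,\omega$, with $|\omega|\gtrsim1$ and $\omega$ bounded in $C^1_x$. Thus
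\[
h_K(\Phi_{\theta'}-z')=\frac{X\big(k_K(\Phi_{\theta'}-z')\big)}{K|\theta-\theta'|\,\omega}.
\]
Integrate by parts in $x$. No derivative falls on $h_K(\Phi_\theta-z)$, so \eqref{eq:level} gives $\int|\mathcal K|\,dz'\lesssim[V]/(K|\theta-\theta'|)$. Exchanging the roles of $\theta$ and $\theta'$ gives the same two bounds for $\int|\mathcal K|\,dz$. Schur's test proves \eqref{eq:pair}.
\end{proof}

\section{Preliminaries}\label{sec:local}

We record the local theory in the form that we need. Let $Y^s$ be the space of functions with $u[\cdot]\in C(J,\HH^s)$ and $\|u\|_{Y^s}^2:=\sum_KK^{2s}Z_K(u)^2<\infty$.

\begin{prop}\label{prop:tri}
Let $s\ge\sigma>\frac14$. There is $\gamma>0$, locally uniform in $(s,\sigma)$, such that
\[
\|\Box^{-1}(f_1f_2f_3)\|_{Y^{s+\gamma}}\lesssim|J|^{1/2}\sum_{i=1}^3\|f_i\|_{Y^s}\prod_{j\ne i}\|f_j\|_{Y^\sigma}.
\]
\end{prop}

\begin{proof}
We may assume that $\sigma=\frac14+\delta<\frac38$. Let $F$ be a product of dyadic pieces of the $f_i$ with frequencies $K_1\ge K_2\ge K_3$. Normalize the function that carries $K_1$ in $Y^s$, and the other two in $Y^\sigma$. Place the last piece in $L^4_tL^\infty_x$ and the first two in $L^\infty_tL^2_x$. Then
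\[
\|F\|_{L^{4/3}_tL^1_x}\lesssim|J|^{1/2}K_1^{-s}K_2^{-\sigma}K_3^{3/4-\sigma}\le|J|^{1/2}K_1^{1/4-s-2\delta}.
\]
If $K\le K_1^{1+\gamma}$ and $\gamma$ is small, \eqref{eq:lin} yields $K^{s+\gamma}Z_K(\Box^{-1}F)\lesssim|J|^{1/2}K_1^{-\delta}$. If $K>K_1^{1+\gamma}$, then \eqref{eq:sep} bounds the same quantity by $C|J|K^{-1}$. These bounds are summable over all four frequencies.
\end{proof}

By contraction, data in $\HH^s$ give a solution that is unique in $Y^s$, on an interval whose length depends only on $s$, $\sigma$ and $\|u[0]\|_{\HH^\sigma}$. On that interval $\|u\|_{Y^s}\lesssim\|u[0]\|_{\HH^s}$, and the dependence on the data is Lipschitz on bounded sets. This is the notion of solution used in the theorems. By conservation of energy, smooth data give global smooth solutions.

\section{Unbounded solutions for $\frac14<s<\frac12$}\label{sec:growth}

In this section we prove Proposition \ref{prop:inst}. Implicit constants depend only on $s$, unless a dependence on $f=(f_0,f_1)$ is indicated. Set
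\[
\alpha:=\frac{1-2s}3\in\Big(0,\frac16\Big).
\]
The following profile is constructed in the appendix.

\begin{prop}\label{prop:profile}
There is a smooth function $W(\tau,Y)$ on $\{\tau\ge0,\ Y>0\}$ such that
\[
2W_{\tau Y}+W^3=0,\qquad W(0,Y)=Y^{-\alpha},\qquad|\partial_\tau^jW|\lesssim Y^{j(1-2\alpha)-\alpha}\quad(j=0,1,2),
\]
and $\|W(\tau,\cdot)\|_{H^s(\frac12,1)}\gtrsim\tau^{\beta_s}$ for large $\tau$.
\end{prop}

\subsection{The pulse}
Let $h\to0$. With a large constant $\mu=\mu(s)$ chosen below, define
\[
b:=\vartheta h^{s-\frac12},\qquad\tau_0:=\frac{\log b}\mu,\qquad T:=\frac{\tau_0}{b^2h},\qquad\kappa:=b^2h^2,\qquad\varepsilon:=b^{-\frac2{1-6\alpha}}.
\]
Since $s<\frac12$ we have $b\to\infty$. Since $s>\frac14$ we have $b^4h\le1$, and therefore $\kappa\le b^{-2}$. Moreover $T\to\infty$, and $\log T\sim\tau_0$ for small $h$.

Let $\chi(Y):=1-\eta(Y/\varepsilon)$. Let $q(Y):=\chi(Y)\eta(Y)Y^{-\alpha}$ for $Y>0$, and $q(Y):=0$ otherwise. The dyadic piece of $q$ at $Y\sim2^{-j}$ has $H^s$ norm $O(2^{-j(1/2-\alpha-s)})$, and $\frac12-\alpha-s=\frac\alpha2$. Hence $\|q\|_{H^s}+\|q\|_{L^4}\lesssim1$.

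Let $p$ be the $1$-periodic extension of $y\mapsto b\,q(y/h)$, a function supported in $[0,2h]$. Let $u$ be the smooth solution with data
\[
u[0]=\big(f_0(x)+p(-x_1),\ f_1(x)+p'(-x_1)\big).
\]
Then $\|u[0]-f\|_{\HH^s}\lesssim bh^{1/2-s}=\vartheta$.

\subsection{The flux through the front}
Let $e$ be the energy density of $u$, and let
\[
\phi:=e+u_t\,\partial_1u=\tfrac12(u_t+\partial_1u)^2+\tfrac12(\partial_2u)^2+\tfrac14u^4 .
\]
The integral of $\phi$ over $\T^2$ is conserved, because the energy and the momentum are. At $t=0$ the pulse contributes neither to $u_t+\partial_1u$ nor to $\partial_2u$. Hence
\[
\int_{\T^2}\phi\,dx\lesssim_f1+b^4h\lesssim1 .
\]
The flux through the null plane $t-x_1=y$ is
\[
\mathcal F(y):=\int_0^T\int_\T\phi(t,t-y,x_2)\,dx_2\,dt .
\]
By averaging, there is $y_*\in[-\frac12,0]$ with $\mathcal F(y_*)\lesssim_fT$. Energy enters the strip $y_*\le t-x_1\le0$ through the plane $y=y_*$ and leaves it through the plane $y=0$. Initially the strip does not meet the pulse, so it contains energy $O_f(1)$. Its energy at time $T$ is nonnegative, and therefore
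\begin{equation}\label{eq:front0}
\mathcal F(0)\le\mathcal F(y_*)+O_f(1)\lesssim_fT .
\end{equation}

\subsection{Variation of the energy of the remainder}
Write
\[
u(t,x)=b\,U(\tau,Y,z),\qquad\tau=b^2ht,\quad Y=\frac{t-x_1}h,\quad z=x_2 .
\]
We work in the box $[0,\tau_0]\times[0,1]\times\T$. Equation \eqref{eq:NLW} becomes
\[
\mathcal N(U):=\kappa U_{\tau\tau}+2U_{\tau Y}-b^{-2}U_{zz}+U^3=0 .
\]
For any smooth function $R$ put
\begin{align*}
\tilde e(R)&:=\tfrac12(\kappa R_\tau+R_Y)^2+\tfrac12R_Y^2+\kappa\big(\tfrac12b^{-2}R_z^2+\tfrac14R^4\big),\\
\tilde\phi(R)&:=\tfrac12\kappa R_\tau^2+\tfrac12b^{-2}R_z^2+\tfrac14R^4 .
\end{align*}
A direct computation gives
\begin{equation}\label{eq:relid}
\partial_\tau\tilde e(R)+\partial_Y\tilde\phi(R)-b^{-2}\partial_z\big((\kappa R_\tau+R_Y)R_z\big)=(\kappa R_\tau+R_Y)\,\mathcal N(R).
\end{equation}

We apply this identity to $R:=U-\chi W$. At $\tau=0$ we have $R=f_0/b$ and $\kappa R_\tau=\frac hb(f_1+\partial_1f_0)-\kappa\chi W_\tau$. Thus
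\begin{equation}\label{eq:init}
\iint\tilde e(R)(0,Y,z)\,dY\,dz\lesssim_fb^{-2}.
\end{equation}
Near $Y=0$ we have $R=U$. Since $\phi=b^4\tilde\phi(U)$, \eqref{eq:front0} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:front}
\iint\tilde\phi(R)(\tau,0,z)\,d\tau\,dz\lesssim_f\tau_0b^{-4},\qquad\iint R^2(\tau,0,z)\,d\tau\,dz\lesssim_f\tau_0b^{-2}.
\end{equation}
Next,
\begin{align*}
\mathcal N(R)&=-3\chi^2W^2R-3\chi WR^2-\mathcal N(\chi W),\\
\mathcal N(\chi W)&=\kappa\chi W_{\tau\tau}+2\chi'W_\tau+(\chi^3-\chi)W^3 .
\end{align*}
The last two terms of $\mathcal N(\chi W)$ are $O(\varepsilon^{-3\alpha})$ and are supported where $Y\sim\varepsilon$. Therefore
\[
\int_0^1|\mathcal N(\chi W)|^2\,dY\lesssim\kappa^2+\varepsilon^{1-6\alpha}\lesssim b^{-2}.
\]

Define
\begin{gather*}
\mathcal A:=\iiint e^{-\mu\tau}\tilde e(R)\,d\tau\,dY\,dz,\qquad
\mathcal B:=\sup_{0\le Y\le1}\iint e^{-\mu\tau}\tilde\phi(R)\,d\tau\,dz,\\
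\mathcal C:=e^{-\mu\tau_0}\iint\tilde e(R)(\tau_0,Y,z)\,dY\,dz .
\end{gather*}
Integrating $R_Y$ from $Y=0$ and using \eqref{eq:front}, we have for every $Y\in[0,1]$
\[
\iint e^{-\mu\tau}R^2\,d\tau\,dz\lesssim\mathcal A+C_f\tau_0b^{-2},\qquad\iint e^{-\mu\tau}R^4\,d\tau\,dz\le4\mathcal B .
\]
Since $|W|\lesssim Y^{-\alpha}\in L^4(0,1)$, it follows that
\[
\iiint e^{-\mu\tau}|\mathcal N(R)|^2\lesssim\mathcal A+\mathcal B+C_f\tau_0b^{-2}.
\]
Multiply \eqref{eq:relid} by $e^{-\mu\tau}$ and integrate over $[0,\tau_0]\times[0,Y_1]\times\T$, for each $Y_1\le1$. With \eqref{eq:init} and \eqref{eq:front} this gives
\[
\mu\mathcal A+\mathcal B+\mathcal C\lesssim C_f\tau_0b^{-2}+\mathcal A^{1/2}\big(\mathcal A+\mathcal B+C_f\tau_0b^{-2}\big)^{1/2},
\]
with a constant independent of $\mu$. We fix $\mu=\mu(s)$ so large that the terms in $\mathcal A$ and $\mathcal B$ on the right are absorbed. Then $\mathcal C\lesssim_f\tau_0b^{-2}$. Since $e^{\mu\tau_0}=b$,
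\begin{equation}\label{eq:Rsmall}
\iint R_Y^2(\tau_0,Y,z)\,dY\,dz\lesssim_f\frac{\log b}b\longrightarrow0 .
\end{equation}

\subsection{Conclusion}
For an interval $I$ let $|g|_{s,I}^2:=\int_I\int_I|g(y)-g(y')|^2|y-y'|^{-1-2s}\,dy\,dy'$. Let a bar denote the average in $z$, and take $I=(\frac12,1)$, where $\chi=1$. By \eqref{eq:Rsmall}, $|\bar R(\tau_0)|_{s,I}\to0$. Since $W$ is bounded for $Y\in I$, Proposition \ref{prop:profile} gives $|W(\tau_0)|_{s,I}\gtrsim\tau_0^{\beta_s}$. Undoing the scaling, we find for small $h$
\[
\|u(T)\|_{H^s(\T^2)}\gtrsim bh^{\frac12-s}\,|\bar U(\tau_0)|_{s,I}\gtrsim\vartheta\,\tau_0^{\beta_s}\sim\vartheta(\log T)^{\beta_s}.
\]
This proves Proposition \ref{prop:inst}.

\section{Global existence for $s>\frac14$}\label{sec:gwp}

In this section we prove Proposition \ref{prop:apriori}. Write $\sigma=\frac14+\delta$. We use a parameter $\gamma>0$ that is small in terms of $\delta$, and then a large dyadic $N$. Implicit constants may depend on $M,R,\delta,\gamma$. The notation $A\lessapprox B$ means $A\lesssim N^{C\gamma}B$, with $C$ depending only on $\delta$.

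\subsection{Strategy}
Choose a dyadic $L\sim N^{1-\gamma}$, and set
\[
v:=S_Nu,\qquad w:=u-v,\qquad E_*:=N^{\frac32-\delta},\qquad\lambda:=E_*^{1/3}=N^{\frac12-\frac\delta3}.
\]
By Bernstein's inequality,
\begin{equation}\label{eq:E0}
E(v(0))\lesssim N^{2-2\sigma}+N^{2-4\sigma}\lesssim N^{\frac32-2\delta}.
\end{equation}
We introduce the smooth weights
\begin{align*}
V_0&:=\sum_{K\le2N}\Big[\big(\lambda^4+(S_Kv)^4\big)^{1/2}+\big(\lambda^4+(N^{-1}S_Kv_t)^4\big)^{1/2}\Big],\\
V&:=V_0+N^{2\gamma}e^{\Delta/L^2}V_0 .
\end{align*}
Since $S_{2N}v=v$, and $S_Hv=S_Hu$ for $H\le N/2$,
\begin{equation}\label{eq:dom}
|S_Hu|+N^{-1}|\partial_tS_Hu|\lesssim V_0^{1/2}\le V^{1/2}\qquad\text{for all }H\le N.
\end{equation}
Finally let
\begin{align*}
a_K&:=Z_K(u)+\frac{\|V^{1/2}u_K\|_{L^2_{t,x}}+K^{-1}\|V^{1/2}\partial_tu_K\|_{L^2_{t,x}}}{\lambda\log(2K)},\\
c_K&:=K^{-\sigma}(1+N/K)^{40/\delta}.
\end{align*}
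We assume that, on $J=[0,T]$,
\begin{equation}\label{eq:boot}
\mathrm{Fl}(v,J)\le E_*\qquad\text{and}\qquad a_K\le\Lambda c_K\ \text{ for all }K,\qquad\text{where }\Lambda:=N^{\delta/6}.
\end{equation}
We shall improve both bounds. There are three steps: the flux controls the weight, the weight controls the high frequencies, and the high frequencies control the variation of the flux.

\subsection{Estimate of the weight}
Let $\MM$ be the operator with kernel $N^2(1+Nd(x,y))^{-n}$, where $n:=20/\gamma$. By \eqref{eq:kernel}, $|S_Nf|+|S_{N/2}f|\lesssim\MM|f|$.

\begin{prop}\label{prop:V}
Assume \eqref{eq:boot}. Then $V\lesssim N^3$, $\MM V_0\lesssim V$, and $[V]\lessapprox\lambda^2$.
\end{prop}

\begin{proof}
The energy bound and Bernstein's inequality give $V\lesssim N^3$ and $|\nabla V_0|\lesssim N^4$. The kernel of $\MM$ is $O(N^{-10})$ for $d>1/L$. For $d\le1/L$ it is bounded by a multiple of the kernel of $N^{2\gamma}e^{\Delta/L^2}$. Since $V\ge1$, this gives $\MM V_0\lesssim V$.

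Fix an admissible pair $(\psi,B)$, and write $X:=X_\psi$. Let $Q$ have a kernel bounded by \eqref{eq:kernel}. We claim that for $1\le p<\infty$
\begin{equation}\label{eq:leaf}
\sup_c\int_{2B}|Qf|^p(\psi(x)+c,x)\,dx\lesssim\sup_c\int_M|f|^p(\psi(y)+c,y)\,dy .
\end{equation}
Indeed, H\"older's inequality bounds $|Qf|^p(t,x)$ by $C\int K^2(1+Kd(x,y))^{-5}|f|^p(t,y)\,dy$. Fix $y$, and push the measure $K^2(1+Kd(x,y))^{-5}dx$ on $2B$ forward by $x\mapsto\tau=\psi(x)-\psi(y)$. Since $|\nabla\psi|=1$ on $2B$ and $\nabla\psi$ is bounded in $C^1$, the coarea formula shows that the image has density $\lesssim K(1+K|\tau|)^{-2}$. This bound is integrable and independent of $y$, which proves \eqref{eq:leaf}.

Let $\rho$ be $S_Kv$ or $N^{-1}S_Kv_t$, with $K\le2N$. We next show that
\begin{equation}\label{eq:rho}
\sup_c\int_{2B}\big(\rho^4+|X\rho|^2\big)(\psi(x)+c,x)\,dx\lesssim E_* .
\end{equation}
For $S_Kv$ this follows from \eqref{eq:fluxbd}, \eqref{eq:leaf} and $XS_Kv=S_KXv+[X,S_K]v$. In the other case write
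\[
\rho=\rho_1-N^{-1}S_K(\nabla\psi\cdot\nabla v),\qquad\rho_1:=N^{-1}S_K(v_t+\nabla\psi\cdot\nabla v).
\]
The second term is treated like $S_Kv$, with $K^{-1}S_K\nabla\psi\cdot\nabla$ in place of $S_K$. By \eqref{eq:fluxbd} and \eqref{eq:leaf}, the integrals of $\rho_1^2$ and $|X\rho_1|^2$ over the graph are $O(E_*/N^2)$ and $O(E_*)$ respectively. By Bernstein's inequality $\rho_1^2\lesssim E_*$, so the integral of $\rho_1^4$ is $O(E_*^2/N^2)=O(E_*)$. This proves \eqref{eq:rho}.

Now $(\lambda^4+\rho^4)^{1/2}\le\lambda^2+\rho^2$ and $|X(\lambda^4+\rho^4)^{1/2}|\le2\lambda^{-1}\rho^2|X\rho|$. Therefore
\[
\sup_c\int_{2B}(V_0+|XV_0|)(\psi(x)+c,x)\,dx\lesssim\big(\lambda^2+E_*^{1/2}+E_*/\lambda\big)\log N\lessapprox\lambda^2 .
\]
To treat $e^{\Delta/L^2}V_0$ on $B$, commute $X$ with $e^{\Delta/L^2}$ and apply \eqref{eq:leaf}, with $p=1$, to $1_{2B}V_0$ and $1_{2B}XV_0$. The complement of $2B$ contributes $O(1)$, by \eqref{eq:kernel}.
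\end{proof}

Interpolating Proposition \ref{prop:weighted} with the $L^\infty_tL^2_x$ bound that comes from $V\lesssim N^3$, we get
\[
\|V^{1/2}e^{\pm itD}P_Kf\|_{L^{2+\gamma}_tL^2_x}\lessapprox\lambda\log(2K)\|f\|_{L^2}.
\]
We combine this with \eqref{eq:str} and with the duals of \eqref{eq:str} and of Proposition \ref{prop:weighted}. The time exponents $1,\frac43,2$ on the side of the source are all smaller than $2+\gamma$, so the Christ--Kiselev lemma applies. Hence, if $K\ge2$ and $u^3=F_1+F_2+V^{1/2}G$, then
\begin{equation}\label{eq:linV}
a_K\lessapprox K^{-\sigma}+\frac{\|P_KF_1\|_{L^1_tL^2_x}}K+\frac{\|F_2\|_{L^{4/3}_tL^1_x}}{K^{1/4}}+\frac{\lambda\log K}K\|G\|_{L^2_{t,x}}.
\end{equation}

\subsection{Boundedness of the high frequencies}\label{ss:high}

\begin{prop}\label{prop:high}
Assume \eqref{eq:boot}. Then $a_K\lessapprox c_K$ for all $K$.
\end{prop}

\begin{proof}
If $K\le N^{1-\delta/10}$, then $u_K=P_Kv$. The energy bound and $V\lesssim N^3$ give $a_K\lesssim N^3\le c_K$.

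Let $K>N^{1-\delta/10}$. Choose $H\sim N^{-\gamma}\min(K,N)$, put $\ell:=S_Hu$, and decompose
\[
u^3=\ell^3+\big(v^3-\ell^3+3v^2w\big)+\mathcal Q,\qquad\mathcal Q:=3vw^2+w^3 .
\]

We place $\ell^3$ in $F_1$. By \eqref{eq:sep}, $P_K(\ell^3)=O(1)$.

By \eqref{eq:dom} the second term is $V^{1/2}G$, with $|G|\lesssim V^{1/2}\sum_{K'>H}|u_{K'}|$. Thus
\[
\|G\|_{L^2_{t,x}}\lessapprox\Lambda\lambda c_H\lessapprox\Lambda\lambda c_{\min(K,N)}.
\]
Since $\lambda^2=N^{1-2\delta/3}$, its contribution to \eqref{eq:linV} is
\[
\lessapprox\Lambda\,\frac{\lambda^2\log K}K\,c_{\min(K,N)}\lessapprox\Lambda N^{-\delta/2}c_K .
\]

Finally write $\mathcal Q=\sum_{K_1>N}\mathcal Q_{K_1}$, where $\mathcal Q_{K_1}$ collects the terms in which the highest dyadic piece of $w$ has frequency $K_1$. H\"older's inequality gives
\begin{align*}
\|\mathcal Q_{K_1}\|_{L^2_tL^1_x}
&\lesssim\|u_{K_1}\|_{L^\infty_tL^2_x}\sum_{N<K_2\le K_1}\|V^{1/2}u_{K_2}\|_{L^2_{t,x}}\\
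&\quad+\|u_{K_1}\|_{L^\infty_tL^2_x}\sum_{N<K_3\le K_2\le K_1}\|u_{K_2}\|_{L^\infty_tL^2_x}\|u_{K_3}\|_{L^4_tL^\infty_x}\\
&\lessapprox\Lambda^3\big(\lambda N^{-\sigma}K_1^{-\sigma}+K_1^{3/4-3\sigma}\big)\lesssim\Lambda^3K_1^{-2\delta}.
\end{align*}
The terms with $K_1<K^{1-\gamma}$ are placed in $F_1$. By \eqref{eq:sep} their image under $P_K$ is $O(1)$. The other terms are placed in $F_2$, and they contribute
\[
\lessapprox\Lambda^3K^{-1/4}\max(N,K^{1-\gamma})^{-2\delta}\le\Lambda^3N^{-\delta/2}K^{-\sigma}.
\]
Since $\Lambda^3=N^{\delta/2}$, the proposition follows from \eqref{eq:linV}.
\end{proof}

\subsection{Variation of the flux}

\begin{prop}\label{prop:var}
Assume \eqref{eq:boot}. Then $\mathrm{Fl}(v,J)\lessapprox N^{\frac32-\frac{11}6\delta}$.
\end{prop}

\begin{proof}
Fix a $1$-Lipschitz $\psi:M\to J$, and let $\chi$ now denote the characteristic function of $\{t<\psi(x)\}$. By \eqref{eq:fluxid} and \eqref{eq:E0}, we must estimate the integral of $\chi v_t$ against
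\[
\Box v+v^3=(1-S_N)v^3-3S_N(v^2w)-S_N\mathcal Q .
\]
Put $\ell:=S_Lu$, $g:=v-\ell$ and $\Theta:=|g|+N^{-1}|g_t|+|w|$. Proposition \ref{prop:high} gives
\begin{equation}\label{eq:Theta}
\|V^{1/2}\Theta\|_{L^2_{t,x}}\lessapprox\lambda N^{-\sigma}=N^{\frac14-\frac43\delta},\qquad\text{so}\qquad N\iint V\Theta^2\lessapprox N^{\frac32-\frac83\delta}.
\end{equation}
By \eqref{eq:sep}, $(1-S_N)\ell^3=O(N^{-10})$. We may thus replace $\Box v+v^3$ by $\mathcal E-S_N\mathcal Q$, where
\[
\mathcal E:=(1-S_N)(v^3-\ell^3)-3S_N(v^2w).
\]
Observe that
\begin{equation}\label{eq:pt}
|v^3-\ell^3|+|v^2w|\lesssim(v^2+\ell^2)\Theta\lesssim V_0\Theta .
\end{equation}
There are three contributions.

\medskip\noindent
\textbf{Case 1}: $\chi v_t$ against $S_N\mathcal Q$. By \eqref{eq:dom} and Proposition \ref{prop:V},
\[
|S_N(\chi v_t)|\lesssim N(\MM V_0)^{1/2}\lesssim NV^{1/2}.
\]
The contribution is therefore $\lesssim N\iint(Vw^2+V^{1/2}|w|^3)$. The first term is covered by \eqref{eq:Theta}. The second one is
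\begin{multline*}
\lesssim N\sum_{K_1\ge K_2\ge K_3>N}\|V^{1/2}u_{K_1}\|_{L^2_{t,x}}\|u_{K_2}\|_{L^\infty_tL^2_x}\|u_{K_3}\|_{L^4_tL^\infty_x}\\
\lessapprox N\lambda\sum_{K_1>N}K_1^{-3\delta}\log K_1\lessapprox N^{\frac32-\frac{10}3\delta}.
\end{multline*}

\medskip\noindent
\textbf{Case 2}: $\chi g_t$ against $\mathcal E$. We move $S_N$ onto $\chi g_t$. Since $\MM$ is symmetric,
\[
\iint V_0|S_N(\chi g_t)|^2\lesssim\iint(\MM V_0)\,g_t^2\lesssim N^2\iint V\Theta^2 .
\]
By \eqref{eq:pt} and the Cauchy--Schwarz inequality, the contribution is $\lesssim N\iint V\Theta^2$.

\medskip\noindent
\textbf{Case 3}: $\chi\ell_t$ against $\mathcal E$. Set
\[
r_1:=(1-S_N)(\chi\ell_t),\qquad r_2:=(1-S_{N/2})(\chi\ell_t\ell^2).
\]
Since $S_{N/2}w=0$, the contribution equals
\begin{equation}\label{eq:case3}
\iint r_1\,(v^3-\ell^3+3v^2w)-3\iint r_2\,w-3\iint\chi\ell_t\,(v+\ell)\,g\,w .
\end{equation}
The last integral is $\lesssim N\iint V\Theta^2$, by \eqref{eq:dom}.

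The first two integrals have only one high frequency factor, but they are concentrated on the thin set $\Omega:=\{|t-\psi(x)|\le1/L\}$. Indeed, if $(t,x)\notin\Omega$, then $\chi(t,\cdot)$ is constant on the ball of radius $1/L$ about $x$. Hence $r_1$ and $r_2$ are $O(N^{-10})$ at $(t,x)$, by \eqref{eq:kernel} and \eqref{eq:sep}. On $\Omega$ we use the bounds
\[
|r_1|\lesssim NV^{1/2},\qquad|r_2|\lesssim NV^{1/2}\big(\ell^4+\MM(\ell^4)\big)^{1/2},
\]
which follow from \eqref{eq:dom}, the Cauchy--Schwarz inequality and $\MM V_0\lesssim V$.

By \eqref{eq:fluxbd},
\[
\iint(1+L|t-\psi(x)|)^{-2}\,v^4\,dx\,dt\lesssim E_*/L .
\]
The weight here changes by a factor at most $(1+Ld(x,y))^2$ when $x$ is replaced by $y$. Since $\ell=S_Lv$, \eqref{eq:kernel} gives the same bound for $\ell^4$ and for $\MM(\ell^4)$. By \eqref{eq:pt} and \eqref{eq:Theta}, the first two integrals in \eqref{eq:case3} are thus
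\[
\lesssim1+N\,(E_*/L)^{1/2}\,\|V^{1/2}\Theta\|_{L^2_{t,x}}\lessapprox N\cdot N^{\frac14-\frac\delta2}\cdot N^{\frac14-\frac43\delta}=N^{\frac32-\frac{11}6\delta}.\qedhere
\]
\end{proof}

\subsection{Conclusion}
Fix $\gamma$ small in terms of $\delta$, and then $N$ large in terms of $M,R,\delta,\gamma$. By Propositions \ref{prop:high} and \ref{prop:var}, the two bounds in \eqref{eq:boot} imply the same bounds with an extra factor $\frac12$. They hold for $T=0$, by \eqref{eq:E0} and $\|u[0]\|_{\HH^\sigma}\le R$. Since $u$ is smooth, $\sup_Ka_K/c_K$ is continuous in $T$, and so is $\mathrm{Fl}(v,J)$, by \eqref{eq:fluxid}. Hence \eqref{eq:boot} holds on the whole interval. In particular $Z_K(u)\le C(N,\delta)K^{-\sigma}$ for all $K$. Summing in $K$ proves Proposition \ref{prop:apriori}.

\section{Nonsqueezing}\label{sec:ns}

We prove Theorem \ref{thm:ns} by finite dimensional approximation, as in \cite{Bbook,Kuk}. Consider
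\begin{equation}\label{eq:trunc}
\Box u+S_K\big((S_Ku)^3\big)=0
\end{equation}
on the space $\mathcal X_K$ of data with $D$-spectrum in $[0,2K]$. This is a finite dimensional Hamiltonian system. Its flow is global, because its Hamiltonian bounds $\|\partial_tu\|_{L^2}$.

By Proposition \ref{prop:tri} there is $\gamma>0$ such that $(f_1,f_2,f_3)\mapsto\Box^{-1}(f_1f_2f_3)$ maps $(Y^{1/2-\gamma})^3$ to $Y^{1/2+\gamma}$, with norm $O(|J|^{1/2})$. So \eqref{eq:trunc} obeys the same local Lipschitz estimates in $Y^{1/2}$ as \eqref{eq:NLW}, uniformly in $K$, and
\[
\big\|\Box^{-1}\big(u^3-S_K((S_Ku)^3)\big)\big\|_{Y^{1/2}}\lesssim K^{-\gamma}\|u\|_{Y^{1/2}}^3 .
\]
By Theorem \ref{thm:gwp}, the solutions of \eqref{eq:NLW} with data in a fixed ball of $\HH^{1/2}$ stay bounded up to time $t$. Iterating the local estimates a bounded number of times, we see that the two flows at time $t$ differ by $O(K^{-\gamma})$ in $\HH^{1/2}$ on the intersection of that ball with $\mathcal X_K$.

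Take $r<r'<R'<R$, and let $K$ be large. The ball of $\mathcal X_K$ of radius $R'$ about the projection of $f$ lies in the ball of radius $R$ about $f$. By Gromov's theorem \cite{Gro}, it contains data whose image at time $t$ under the flow of \eqref{eq:trunc} satisfies $|z_j-\zeta|>r'$. The solution of \eqref{eq:NLW} with these data satisfies $|z_j(u[t])-\zeta|>r'-O(K^{-\gamma})>r$. This proves Theorem \ref{thm:ns}.

\appendix
\section{The self-similar profile}

We prove Proposition \ref{prop:profile}. We look for $W=Y^{-\alpha}F(\zeta)$, with $\zeta=\tau Y^{1-2\alpha}$. The equation becomes
\begin{equation}\label{eq:F}
2(1-2\alpha)\zeta F''+2(1-3\alpha)F'+F^3=0,\qquad F(0)=1 .
\end{equation}
The Taylor coefficients must satisfy
\[
2(n+1)\big((1-2\alpha)n+1-3\alpha\big)F_{n+1}=-(F^3)_n .
\]
The factor on the left is at least $n+1$. So the series is majorized by the solution of $y'=y^3$, $y(0)=1$, and it converges near $0$.

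Put $\zeta=(1-2\alpha)r^2/2$ and $G(r):=F(\zeta)$. Then
\[
G''+\frac\nu rG'+G^3=0,\qquad\nu:=\frac{1-4\alpha}{1-2\alpha}=\frac{8s-1}{4s+1}\in\Big(\frac12,1\Big).
\]
The function $H:=\frac12G'^2+\frac14G^4$ satisfies
\[
-\frac{2\nu}rH\le H'=-\frac\nu rG'^2\le0 .
\]
Hence $G$ is global, $|G|,|G'|\le1$, and $H\gtrsim r^{-2\nu}$ for $r\ge1$. It follows that $F$ and $F'$ are bounded on $[0,\infty)$, and so is $F''$, by \eqref{eq:F}. This gives the bounds on $\partial_\tau^jW$.

To find the asymptotics of $H$, let $\tilde H:=H+\frac\nu{3r}GG'$. Then
\[
\tilde H'=-\frac{4\nu}{3r}H-\frac{\nu(\nu+1)}{3r^2}GG' .
\]
For $r\ge1$ we have $|GG'|\lesssim H^{3/4}\lesssim r^{\nu/2}H$. Thus, for large $r$,
\[
\frac{\tilde H}H=1+O(r^{\frac\nu2-1}),\qquad(\log\tilde H)'=-\frac{4\nu}{3r}+O(r^{\frac\nu2-2}).
\]
The last error is integrable, so $r^{4\nu/3}H(r)$ has a finite positive limit.

Let $\tau$ be large and $I:=(\frac12,1)$. Set $\rho:=(2\tau/(1-2\alpha))^{1/2}$ and $a:=\rho^{-\nu/3}$, so that $a\rho\to\infty$. For $Y\in I$ we have $W=Y^{-\alpha}G(r)$, with $r=\rho Y^{1/2-\alpha}\sim\rho$. There $|G|\lesssim a$, $|G'|\lesssim a^2$ and $|G''|\lesssim a^3$. Moreover
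\[
\int_IG'(r)^2\,dY\sim\int_{2^{\alpha-1/2}\rho}^\rho G'^2\,\frac{dr}r=\frac{H(2^{\alpha-1/2}\rho)-H(\rho)}\nu\sim a^4 .
\]
Consequently $\|W\|_{H^1(I)}\gtrsim a\,(a\rho)$ and $\|W\|_{H^2(I)}\lesssim a\,(a\rho)^2$. The interpolation inequality $\|W\|_{H^1(I)}^{2-s}\lesssim\|W\|_{H^s(I)}\|W\|_{H^2(I)}^{1-s}$ now yields
\[
\|W(\tau,\cdot)\|_{H^s(I)}\gtrsim a\,(a\rho)^s=\rho^{\,s-\frac{\nu(1+s)}3}=\rho^{\frac{(1-2s)^2}{3(1+4s)}}\sim\tau^{\beta_s}.
\]
This proves Proposition \ref{prop:profile}.

\end{document}
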